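\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cF{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\bfi{\mathbf{i}}
\def\bfu{\mathbf{u}}

\begin{document}
\title{On Equitable List Colorings of Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kostochka, Pelsmajer and West [\emph{J.~Graph Theory, 2003}] conjectured a list version of the Hajnal--Szemer\'edi theorem: if an $n$-vertex graph has maximum degree less than $k$ and every vertex has a list of $k$ colors, then the graph can be properly colored from the lists with no color used more than $\lceil n/k\rceil$ times.
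We prove this conjecture for all $n$ and $k$, in a stronger form that also gives the best possible bound on the number of classes of size $\lceil n/k\rceil$.
The proof resembles the reachability-and-transferral scheme of Han's lattice-based absorbing method and uses recoloring moves of Kierstead and Kostochka.
\end{abstract}

\maketitle

\section{Introduction}

Graph coloring is the standard model for distributing conflicting tasks among resources.
In applications such as scheduling, two further requirements are common: no resource should be overloaded, and each task can use only some of the resources.
The first requirement leads to equitable coloring and the second to list coloring.

Under a maximum degree condition, each requirement alone is well understood.
The Hajnal--Szemer\'edi theorem~\cite{HS} states that every graph $G$ with $\Delta(G)<k$ has a proper $k$-coloring in which any two classes differ in size by at most one.
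Under the same condition, the greedy algorithm colors $G$ from arbitrary lists of size $k$.
This note concerns the two requirements together.

A \emph{$k$-assignment} $L$ gives each vertex $v$ a set $L(v)$ of $k$ colors.
An \emph{$L$-coloring} is a proper coloring $f$ with $f(v)\in L(v)$ for every $v$.
An $n$-vertex graph is \emph{equitably $k$-choosable} if for every $k$-assignment $L$ it has an $L$-coloring that uses each color at most $\lceil n/k\rceil$ times.
Kostochka, Pelsmajer and West introduced this notion and posed the following problem.

\begin{conjecture}\cite{KPW}\label{conj}
Every graph $G$ is equitably $k$-choosable for every $k>\Delta(G)$.
\end{conjecture}

Earlier progress includes the following results, where $\Delta=\Delta(G)$.
\begin{itemize}
\item Kostochka, Pelsmajer and West~\cite{KPW} verified the conjecture for several classes, including forests and graphs with at most $2k$ vertices.
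\item Pelsmajer~\cite{Pel} and, independently, Wang and Lih~\cite{WL} proved it for $\Delta\le3$. They also showed that lists of size quadratic in $\Delta$ always suffice.
\item Kierstead and Kostochka~\cite{KK13} proved it for $\Delta\le7$. They showed that lists of size about $7\Delta/6$ suffice in general, and that size $\Delta+2$ suffices when $n\ge\Delta^3$.
\item Kierstead, Kostochka and Xiang~\cite{KKX} treated planar graphs with $k\ge9$. They worked with \emph{strongly equitable} colorings, in which the number of classes of size $\lceil n/k\rceil$ is also restricted.
\end{itemize}
For recent extensions of the Hajnal--Szemer\'edi theorem in other directions, see~\cite{CDKWY,LY,NZ}.

We prove Conjecture~\ref{conj} in full, in the strongly equitable form (see Theorem~\ref{thm:main} below).
The problem is related to the theory of perfect matchings in complexes.
Suppose that $n=ks$ and all lists are equal.
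Then an equitable coloring is a perfect matching in the top level of the complex of independent sets of size at most $s$.
Every independent $j$-set extends in at least $n-jk=(1-j/s)n$ ways, and this is the degree sequence studied by Keevash and Mycroft~\cite{KM}.
Han~\cite{Han} reproved their characterization of such complexes using his \emph{lattice-based absorbing method}~\cite{Han17}.
In that method one first groups the vertices into classes whose members are interchangeable, or \emph{reachable} in the sense of Lo and Markstr\"om~\cite{LM}.
One then corrects the sizes of the classes by \emph{transferrals}, which come from two edges whose intersection patterns with the classes differ by the move of a single vertex.

Those theorems require $s$ to be fixed and $n$ to be large.
They also concern a single complex, whereas lists give one complex for each color.
Our argument resembles the scheme of~\cite{Han}, but works with a coloring that misses just one vertex.
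There are two steps:
\begin{itemize}
\item[(1)] find a set $B$ of mutually reachable vertices that has one vertex too many, and an absorbing set $A$ that can make room in any one of its colors;
\item[(2)] show by double counting that some transferral between $A$ and $B$ either lets us complete the coloring or improves the absorbing set.
\end{itemize}

The digraph on the colors, the solo pairs and the idea of weighting them are taken from the proofs of the Hajnal--Szemer\'edi theorem in~\cite{KK08,KKMS}; see also~\cite{KK13}.
Those proofs recolor part of the graph by induction, a step that is not available when the lists differ.
We replace it with two ingredients.
First, we measure progress by the numbers of movable \emph{vertices} on the levels of $A$, compared lexicographically, in the spirit of Haxell's alternating tree argument~\cite{Hax}.
Second, where we cannot bound the degree into $B$ of each vertex of $A$, we bound it on average, using the edges that the other color classes are forced to send to $A$.
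The only external result in the proof is the Hajnal--Szemer\'edi theorem, which is used only when all lists are equal.

\section{The main theorem}

\subsection{Barriers to an equitable coloring}

Two well-known examples show that the condition $\Delta(G)<k$ cannot be relaxed.
They are instances of the two types of barrier in~\cite{KM,Han}.
In both, all vertices have the same list of $k$ colors.

\begin{construction}[Space barrier]
Let $G$ have maximum degree $k$ and contain $K_{k+1}$.
Each color class meets this clique at most once, so $G$ has no coloring from the lists.
\end{construction}

\begin{construction}[Divisibility barrier]\label{con:div}
Let $k$ be odd and $G=K_{k,k}$.
In an equitable coloring each class would consist of two vertices from the same side.
This is impossible, as the sides have odd size.
\end{construction}

\subsection{Statement of the theorem}

Our main result says that one more color removes every obstruction, whatever the lists are.

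\begin{theorem}\label{thm:main}
Let $k,s,q$ be positive integers with $q\le k$, and let $G$ be a graph on $n=k(s-1)+q$ vertices with $\Delta(G)<k$.
For every $k$-assignment $L$, there is an $L$-coloring of $G$ in which each color is used at most $s$ times and at most $q$ colors are used exactly $s$ times.
\end{theorem}

Since $s=\lceil n/k\rceil$, this proves Conjecture~\ref{conj}.
Taking all lists equal shows that neither $s$ nor $q$ can be decreased in the conclusion, for any $G$.
We derive Theorem~\ref{thm:main} from a result on absorbing a single vertex.

\section{The main technical result}

Fix positive integers $k,s$, a graph $G$ on $n\le ks$ vertices with $\Delta(G)<k$, and a $k$-assignment $L$.
Let $\Gamma:=\bigcup_vL(v)$.
We write $d(v,X)$ for the number of neighbors of $v$ in $X$, and $e(X,Y)$ for the number of edges between disjoint sets $X$ and $Y$.

A \emph{near-coloring} is an $L$-coloring $f$ of $G-p$, for some vertex $p$, that uses each color at most $s$ times.
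We call $p$ its \emph{uncolored vertex}.
A color is \emph{full} if it is used exactly $s$ times, and \emph{light} otherwise.
In particular, unused colors of $\Gamma$ are light.
Since $n-1<ks$, at most $k-1$ colors are full.

A color $\alpha$ is \emph{free at} a vertex $v$ if $\alpha\in L(v)$ and the class $f^{-1}(\alpha)$ contains neither $v$ nor a neighbor of $v$.
The \emph{index vector} of a coloring or near-coloring $f$ is $(|f^{-1}(\alpha)|)_{\alpha\in\Gamma}\in\mathbb Z^\Gamma$.
Let $\bfu_\alpha$ denote the unit vector of the color $\alpha$.

\begin{theorem}\label{thm:tech}
Let $\bfi$ be the index vector of a near-coloring.
Then at least one of the following holds.
\begin{enumerate}[label=$(\roman*)$]
\item {\bf Absorption:} $G$ has an $L$-coloring with index vector $\bfi+\bfu_\lambda$ for some light color $\lambda$.\label{it:abs}
\item {\bf Boundary case:} Exactly $k-1$ colors are full, and in some near-coloring with index vector $\bfi$, a light color is free at a vertex whose color is full.\label{it:bd}
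\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on $n$.
If $s=1$, then $n=q\le k$ and we greedily give the vertices distinct colors.
So let $s\ge2$.
Deleting a vertex and applying the induction hypothesis gives a near-coloring with at most $q-1$ full colors.
(When $q=1$, all its classes have size at most $s-1$.)
Apply Theorem~\ref{thm:tech} to its index vector.
If \ref{it:abs} holds, we are done.

Suppose that \ref{it:bd} holds.
Then $q=k$ and $n=ks$, so any $L$-coloring of $G$ with classes of size at most $s$ is as required.
If all lists are equal, the Hajnal--Szemer\'edi theorem provides one.
Thus we may assume that $|\Gamma|\ge k+1$.
It suffices to find a near-coloring with at most $k-2$ full colors, because Theorem~\ref{thm:tech} then gives \ref{it:abs} for its index vector.

By \ref{it:bd}, there are a near-coloring $f$ with $k-1$ full colors, a vertex $w$ whose color is full, and a light color $\lambda$ that is free at $w$.
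The light colors are used $s-1$ times in total.
If $\lambda$ is used at most $s-2$ times, then recoloring $w$ with $\lambda$ leaves $k-2$ full colors.
Otherwise all other light colors are unused.
As $|\Gamma|\ge k+1$, there is such a color $\lambda'$, and it belongs to the list of some vertex $v$.
If $v$ is uncolored, then giving it color $\lambda'$ completes the coloring.
If $f(v)$ is full, recolor $v$ with $\lambda'$.
If $f(v)=\lambda$, recolor $v$ with $\lambda'$ and $w$ with $\lambda$.
Since $s\ge2$, in each of the last two cases exactly $k-2$ colors are now full.
\end{proof}

We turn to Theorem~\ref{thm:tech}.
\emph{From here to the end of Section~\ref{sec:count}, we fix $\bfi$, assume that both \ref{it:abs} and \ref{it:bd} fail, and consider only near-colorings with index vector $\bfi$.}
All of them have the same light colors.

Let $f$ be a near-coloring with uncolored vertex $p$.
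Suppose that $\cS\subseteq\Gamma$ contains all light colors, and put $t(\cS):=k-|\Gamma\setminus\cS|$.
Every color outside $\cS$ is full, so
\begin{equation}\label{eq:t}
t(\cS)\ge1,\qquad |f^{-1}(\cS)|<t(\cS)\,s,\qquad\text{and}\qquad |L(v)\cap\cS|\ge t(\cS)\ \text{ for every vertex }v.
\end{equation}

We first define the absorbing set.
Let $D_f$ be the digraph on $\Gamma$ with an arc from $\alpha$ to $\beta$ whenever $\beta$ is free at some vertex of color $\alpha$.
Let $\cA_0$ be the set of light colors.
Given $\cA_0,\dots,\cA_j$, write $\cA_{\le j}$ for their union and put
\[
W_j:=\{v\ne p:\ f(v)\notin\cA_{\le j}\text{ and some color of }\cA_j\text{ is free at }v\},\qquad \cA_{j+1}:=f(W_j).
\]
Thus the \emph{level} $\cA_j$ consists of the colors from which a shortest directed path to $\cA_0$ has length $j$.
In particular,
\begin{equation}\label{eq:level}
\text{if a color of $\cA_j$ is free at a vertex $v\ne p$, then $f(v)\in\cA_{\le j+1}$.}
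\end{equation}
Set
\[
\cA:=\bigcup_{j\ge0}\cA_j,\qquad A:=f^{-1}(\cA),\qquad a:=t(\cA).
\]
A color in $\cA_{j+1}$ is \emph{wide} if some vertex of that color has at least two free colors in $\cA_j$, and \emph{narrow} otherwise.
Let $\cN_j$ consist of $\cA_{\le j}$ together with the wide colors of $\cA_{j+1}$.

Next, let $\cB$ be the set of colors that can be reached in $D_f$, by a path of length zero or more, from a color that is free at $p$.
Set
\[
B:=\{p\}\cup f^{-1}(\cB),\qquad b:=|\cB|.
\]
Our first lemma says that the vertices of $B$ are interchangeable.
It also shows that $|B|\equiv1\pmod s$, as for a side of the graph in Construction~\ref{con:div}.

\begin{lemma}[Reachability Lemma]\label{lem:reach}
The following hold for every near-coloring $f$.
\begin{enumerate}[label=$(\alph*)$]
\item We have $b\ge1$, $\cA\cap\cB=\emptyset$ and $|B|=bs+1$. In particular, no color of $\cA$ is free at $p$.\label{r:a}
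\item Every $y\in B$ has a neighbor of each color in $L(y)\setminus\cB$.\label{r:b}
\item For every $y\in B$, there is a near-coloring with uncolored vertex $y$ that agrees with $f$ outside $B$ and uses only colors of $\cB$ on $B\setminus\{y\}$.\label{r:c}
\end{enumerate}
\end{lemma}

We call $(y,z)\in B\times A$ a \emph{solo pair} if $f(z)\in L(y)$ and $z$ is the unique neighbor of $y$ with color $f(z)$.
In this case $y$ can replace $z$ in its color class, so solo pairs are our transferrals between $A$ and $B$.
For $z\in A$, let $\kappa(z)$ be the number of solo pairs containing $z$, and put
\[
S:=\{z\in A:\ \kappa(z)>0\}.
\]
For a solo pair $(y,z)$ with $f(z)\in\cA_j$, let
\[
X(y,z):=\{w\in W_j:\ wy\in E(G)\text{ and }f(z)\text{ is the only color of }\cA_j\text{ free at }w\}.
\]
These are the vertices that $W_j$ may lose when $y$ replaces $z$.

A near-coloring is \emph{optimal} if the sequence $(|W_0|,|W_1|,\dots)$ is lexicographically largest among all near-colorings with index vector $\bfi$, with any choice of uncolored vertex.

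\begin{lemma}[Exchange Lemma]\label{lem:ex}
Let $f$ be optimal and let $(y,z)$ be a solo pair with $f(z)\in\cA_j$. Then
\begin{enumerate}[label=$(\alph*)$]
\item no color of $\cN_j$ is free at $z$;\label{e:a}
\item $\kappa(z)\le1+d(y,B)+|X(y,z)|$.\label{e:b}
\end{enumerate}
\end{lemma}

The last lemma bounds the number of edges between $A$ and $B$.

\begin{lemma}\label{lem:count}
If $f$ is optimal, then $e(A,B)\le b|A|+(a-1)|A\setminus S|$.
\end{lemma}

These three lemmas lead to a contradiction as follows.

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
Let $f$ be optimal.
For $y\in B$, let $S(y)$ be the set of vertices $z$ such that $(y,z)$ is a solo pair, and define
\[
\omega(y):=d(y,A)+(a-1)\sum_{z\in S(y)}\frac1{\kappa(z)}.
\]
By Lemma~\ref{lem:count} and~\eqref{eq:t},
\[
\sum_{y\in B}\omega(y)=e(A,B)+(a-1)|S|\le(a+b-1)|A|<(a+b-1)as.
\]
Since $|B|>bs$, we obtain a contradiction once we show that
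\begin{equation}\label{eq:goal}
\omega(y)\ge\frac{a(a+b-1)}{b}=a+\frac{a(a-1)}b\qquad\text{for every }y\in B.
\end{equation}

Fix $y\in B$.
Put $a_y:=|L(y)\cap\cA|$ and $r:=d(y,A)-a_y$.
We have $a_y\ge a$ by~\eqref{eq:t}.
By Lemma~\ref{lem:reach}, each color of $L(y)\cap\cA$ appears on a neighbor of $y$.
Hence $r\ge0$ and $d(y,A)\ge a+r$.
At most $r$ of these colors appear on more than one neighbor of $y$, so
\begin{equation}\label{eq:solo}
|S(y)|\ge a_y-r\ge a-r\qquad\text{and}\qquad d(y,A)-|S(y)|\le2r.
\end{equation}
At least $k-b-a_y$ colors of $L(y)$ lie outside $\cA\cup\cB$.
Each of them appears on a neighbor of $y$ outside $A\cup B$.
Therefore
\begin{equation}\label{eq:dB}
1+d(y,B)\le k-(a_y+r)-(k-b-a_y)=b-r.
\end{equation}
In particular, $r\le b-1$.

If $a=1$, then~\eqref{eq:goal} follows from $d(y,A)\ge a$.
If $r\ge a$, then $b>a$ and $\omega(y)\ge2a$, which again gives~\eqref{eq:goal}.
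So assume that $a\ge2$ and $r<a$, and choose distinct $z_1,\dots,z_{a-r}\in S(y)$.

The vertices $z_i$ have distinct colors.
A vertex $w\in X(y,z_i)$ determines $f(z_i)$, because $w$ lies in only one set $W_j$ and has only one free color in $\cA_j$.
Thus the sets $X(y,z_i)$ are pairwise disjoint.
Moreover, a vertex of $W_j$ has its color in $\cA_{j+1}$ and has a free color in $\cA_j\subseteq\cN_{j+1}$, so it is not in $S$ by Lemma~\ref{lem:ex}\ref{e:a}.
Hence the sets $X(y,z_i)$ consist of neighbors of $y$ in $A\setminus S(y)$, and their total size is at most $2r$ by~\eqref{eq:solo}.
Lemma~\ref{lem:ex}\ref{e:b} and~\eqref{eq:dB} now give
\[
\sum_{i=1}^{a-r}\kappa(z_i)\le(a-r)(b-r)+2r.
\]
Consider the $a$ positive numbers consisting of $\kappa(z_1),\dots,\kappa(z_{a-r})$ and $r$ copies of $a-1$.
Their sum is at most
\[
(a-r)(b-r)+2r+r(a-1)=ab-r(b-1-r)\le ab.
\]
By the Cauchy--Schwarz inequality, the sum of their reciprocals is at least $a^2/(ab)=a/b$.
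Consequently
\[
\omega(y)\ge a+(a-1)\left(\frac r{a-1}+\sum_{i=1}^{a-r}\frac1{\kappa(z_i)}\right)\ge a+\frac{a(a-1)}b.
\]
This proves~\eqref{eq:goal}.
\end{proof}

Lemmas~\ref{lem:reach} and~\ref{lem:ex} are proved in Section~\ref{sec:ex}, and Lemma~\ref{lem:count} in Section~\ref{sec:count}.

\section{Proof of the Exchange Lemma}\label{sec:ex}

\subsection{Tools}

We use the standard operation of shifting vertices along a path of colors, as in~\cite{KK08}.

\begin{proposition}\label{prop:shift}
Let $f$ be a near-coloring with uncolored vertex $p$.
Let $\alpha_1,\dots,\alpha_h$ be a directed path in $D_f$ such that $\alpha_1$ is free at $p$.
Then $G$ has an $L$-coloring with index vector $\bfi+\bfu_{\alpha_h}$ that differs from $f$ only at $p$ and at one vertex of each of the colors $\alpha_1,\dots,\alpha_{h-1}$.
All these vertices receive colors on the path.
\end{proposition}

\begin{proof}
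Let $v_0:=p$.
For $1\le i<h$, choose a vertex $v_i$ of color $\alpha_i$ at which $\alpha_{i+1}$ is free.
Give $v_i$ the color $\alpha_{i+1}$ for each $0\le i<h$.
The colors on the path are distinct, so each class receives at most one new vertex.
That vertex has the color in its list and has no neighbor in the old class.
Only the class of $\alpha_h$ changes its size, and it grows by one.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reach}]
The vertex $p$ has fewer than $k$ neighbors, so some color is free at $p$, and $b\ge1$.
If $\cA\cap\cB\ne\emptyset$, then $D_f$ has a directed path from a color free at $p$ to a light color.
Proposition~\ref{prop:shift} then gives outcome \ref{it:abs} of Theorem~\ref{thm:tech}, contrary to our assumption.
Hence $\cA\cap\cB=\emptyset$.
In particular all colors of $\cB$ are full, so $|B|=bs+1$.
This proves \ref{r:a}.

By the definition of $\cB$, every color free at a vertex $y\in B$ lies in $\cB$.
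So does the color of $y$, if it has one.
This proves \ref{r:b}.

For \ref{r:c}, we may assume that $y\ne p$.
Take a directed path from a color free at $p$ to $f(y)$; it lies in $\cB$.
Apply Proposition~\ref{prop:shift} to this path.
The color of $y$ does not change, so uncoloring $y$ restores the index vector $\bfi$.
\end{proof}

\subsection{The exchange}

The idea is to make $y$ the uncolored vertex and then let it replace $z$.
This does not disturb the levels before that of $z$, so optimality allows us to compare what $W_j$ gains with what it loses.

\begin{proof}[Proof of Lemma~\ref{lem:ex}]
Write $\alpha:=f(z)$.
Start with the near-coloring given by Lemma~\ref{lem:reach}\ref{r:c} for $y$, uncolor $z$, and give $y$ the color $\alpha$.
Since $(y,z)$ is a solo pair, the result is a near-coloring $g$ with index vector $\bfi$ and uncolored vertex $z$.
It agrees with $f$ on $A\setminus\{z\}$ and uses only colors of $\cB$ on $B\setminus\{y\}$.
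Its class of color $\alpha$ is $(f^{-1}(\alpha)\setminus\{z\})\cup\{y\}$.
Every other color of $\cA$ has the same class in $f$ and $g$, and hence
\begin{equation}\label{eq:same}
\text{each color of $\cA\setminus\{\alpha\}$ is free at the same vertices in $f$ and in $g$.}
\end{equation}
Let $\cA'_h$ and $W'_h$ be the sets defined from $g$ in place of $f$.

We claim that $\cA'_h=\cA_h$ for $h\le j$ and $W'_h=W_h$ for $h<j$.
Clearly $\cA'_0=\cA_0$.
Suppose that $h<j$ and the levels agree up to level $h$.
As $\alpha\notin\cA_{\le h}$, the colors of $\cA_{\le h}$ have the same classes in $f$ and $g$.
Let $Y$ be the set of all vertices outside these classes, colored or not, at which a color of $\cA_h$ is free.
By~\eqref{eq:same}, the set $Y$ is the same for $f$ and $g$.
By Lemma~\ref{lem:reach}\ref{r:a}, applied to both near-colorings, $Y$ contains neither $p$ nor $z$.
Therefore $W_h=Y=W'_h$.
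This set lies in $A\setminus\{z\}$, where $f$ and $g$ agree, so $\cA'_{h+1}=\cA_{h+1}$.
The claim follows by induction.

Now let $w\in W_j\setminus X(y,z)$.
In $f$, either a color of $\cA_j\setminus\{\alpha\}$ is free at $w$, or $\alpha$ is free at $w$ and $wy\notin E(G)$.
In both cases that color remains free at $w$ in $g$.
Since $g(w)=f(w)\notin\cA_{\le j}$, we get
\begin{equation}\label{eq:keep}
W_j\setminus X(y,z)\subseteq W'_j.
\end{equation}

Every wide color of $\cA_{j+1}$ appears on a vertex of $W_j\setminus X(y,z)$, so it belongs to $\cA'_{j+1}$.
Together with the claim, this gives $\cN_j\subseteq\cA'_{\le j+1}$.
By Lemma~\ref{lem:reach}\ref{r:a}, no color of $\cN_j$ is free at $z$ in $g$.
By~\eqref{eq:same}, no color of $\cN_j\setminus\{\alpha\}$ is free at $z$ in $f$.
Neither is $\alpha=f(z)$, and \ref{e:a} follows.

For \ref{e:b}, let $K$ be the set of vertices $y'\in B\setminus\{y\}$ such that $(y',z)$ is a solo pair and $y'y\notin E(G)$.
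Then $|K|\ge\kappa(z)-1-d(y,B)$.
In $g$, each vertex of $K$ has a color from $\cB$, and $\alpha$ is free at it.
Thus $K\subseteq W'_j$.
Also $K\cap W_j=\emptyset$, because $W_j\subseteq A$.
Since $f$ is optimal and $W'_h=W_h$ for all $h<j$, it follows from~\eqref{eq:keep} that
\[
|W_j|\ge|W'_j|\ge|W_j|-|X(y,z)|+|K|.
\]
Hence $|K|\le|X(y,z)|$, which proves \ref{e:b}.
\end{proof}

\section{Proof of Lemma~\ref{lem:count}}\label{sec:count}

For $j\ge0$, let $\cF_j:=\Gamma\setminus(\cN_j\cup\cB)$.
Thus $\cN_j$, $\cF_j$ and $\cB$ partition $\Gamma$, and $\cF_0\supseteq\cF_1\supseteq\cdots$.
For $z\in A$, let $j(z)$ be the index with $f(z)\in\cA_{j(z)}$.
Let $d^-(z)$ and $d^+(z)$ be the numbers of neighbors of $z$ with colors in $\cN_{j(z)}$ and in $\cF_{j(z)}$, respectively.

The Exchange Lemma controls $d^-(z)$ for $z\in S$, but it says nothing about $d^+(z)$.
We estimate the sum of the $d^+(z)$ by counting these edges from their other ends.
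Let $U$ be the set of vertices in $\bigcup_jW_j$ whose color is narrow.

\begin{proposition}\label{prop:far}
We have $\sum_{z\in A}\bigl(|\cF_{j(z)}|-d^+(z)\bigr)\le|U|$.
\end{proposition}

\begin{proof}
For $\gamma\in\cF_0$, let $\cS_\gamma$ be the union of the levels $\cA_j$ for which $\gamma\in\cF_j$.
Put $Z_\gamma:=f^{-1}(\cS_\gamma)$ and $V_\gamma:=f^{-1}(\gamma)$.
Note that $\gamma$ is full, $\gamma\notin\cS_\gamma$, and $\cS_\gamma$ contains all light colors.
Changing the order of summation gives
\begin{equation}\label{eq:swap}
\sum_{z\in A}\bigl(|\cF_{j(z)}|-d^+(z)\bigr)=\sum_{\gamma\in\cF_0}\bigl(|Z_\gamma|-e(Z_\gamma,V_\gamma)\bigr).
\end{equation}
There are three possibilities for $\gamma$:
\begin{itemize}
\item $\gamma\notin\cA$, and then $\cS_\gamma=\cA$;
\item $\gamma\in\cA_h$ is wide, and then $h\ge2$ and $\cS_\gamma=\cA_{\le h-2}$;
\item $\gamma\in\cA_h$ is narrow, and then $h\ge1$ and $\cS_\gamma=\cA_{\le h-1}$.
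\end{itemize}
In the first two cases,~\eqref{eq:level} shows that no color of $\cS_\gamma$ is free at a vertex of $V_\gamma$.
In the third case it shows that any such color lies in $\cA_{h-1}$.
As $\gamma$ is narrow, a vertex of $V_\gamma$ then has one free color in $\cS_\gamma$ if it belongs to $U$, and none otherwise.

By~\eqref{eq:t}, the list of each $v\in V_\gamma$ contains at least $t(\cS_\gamma)$ colors of $\cS_\gamma$.
Each of them that is not free at $v$ appears on a neighbor of $v$.
Hence in all three cases
\[
e(Z_\gamma,V_\gamma)\ge t(\cS_\gamma)\,s-|U\cap V_\gamma|\ge|Z_\gamma|-|U\cap V_\gamma|,
\]
where the last step uses~\eqref{eq:t} again.
Substituting this into~\eqref{eq:swap} proves the proposition.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
For $z\in A$, define $m(z):=t(\cN_{j(z)})-1-d^-(z)$.
Since $t(\cN_j)=k-b-|\cF_j|$, we have
\[
d(z,B)\le k-1-d^-(z)-d^+(z)=b+m(z)+\bigl(|\cF_{j(z)}|-d^+(z)\bigr).
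\]
Summing over $z$ and applying Proposition~\ref{prop:far} gives
\begin{equation}\label{eq:sum}
e(A,B)\le b|A|+\sum_{z\in A}\bigl(m(z)+\mathbf 1_U(z)\bigr).
\end{equation}
It suffices to show that the term of $z$ in this sum is at most $0$ for $z\in S$, and at most $a-1$ otherwise.

Let $z\in S$.
By Lemma~\ref{lem:ex}\ref{e:a}, no color of $\cN_{j(z)}$ is free at $z$.
In particular $z\notin U$.
Moreover, every color of $L(z)\cap\cN_{j(z)}$ other than $f(z)$ appears on a neighbor of $z$.
By~\eqref{eq:t}, this gives $m(z)\le0$.

For every $z\in A$ we have $m(z)\le a-1-d^-(z)$, because $\cN_{j(z)}\subseteq\cA$.
This settles the case $z\notin S\cup U$.

Finally, let $z\in U$.
Then $W_0\ne\emptyset$, so a light color is free at a vertex whose color is full.
Since outcome \ref{it:bd} of Theorem~\ref{thm:tech} fails, at most $k-2$ colors are full.
Thus $L(z)$ contains at least two light colors, and neither of them is $f(z)$.
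At most one light color is free at $z$: this follows from the narrowness of $f(z)$ if $j(z)=1$, and from~\eqref{eq:level} if $j(z)\ge2$.
So $z$ has a neighbor with a light color, and $d^-(z)\ge1$.
Hence $m(z)+1\le a-1$, as required.
\end{proof}

\section{Concluding Remarks}

We have proved the conjecture of Kostochka, Pelsmajer and West with no restriction on the order or the degree of the graph.
Unlike the absorbing set in~\cite{Han}, which must accommodate every small leftover set, ours has to take only one vertex and is rebuilt after each exchange.
This is why no error terms appear.

The proof uses optimality only to compare $f$ with the near-colorings obtained from it by one exchange, so it describes a local search.
The sequence $(|W_0|,|W_1|,\dots)$ can be nonzero only in its first $k-1$ terms, and thus each application of Theorem~\ref{thm:tech} needs at most $(n+1)^{k-1}$ exchanges.
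Together with the algorithm of~\cite{KKMS} for equal lists, this finds the coloring of Theorem~\ref{thm:main} in polynomial time for each fixed $k$.
We do not know whether the running time can be made polynomial in both $n$ and $k$.

Kostochka, Pelsmajer and West~\cite{KPW} also made a second conjecture, of Brooks type: every connected graph of maximum degree $k\ge3$ is equitably $k$-choosable, except for $K_{k+1}$ and, when $k$ is odd, $K_{k,k}$.
Our argument does not settle it.
If vertices of degree $k$ are allowed, then~\eqref{eq:dB} and~\eqref{eq:sum} each lose one unit per vertex, and one would have to recover this loss from the absence of the two barriers.

\end{document}
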